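# Dual Grothendieck spaces of cotype 2

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**Abstract.** We construct a separable Banach space $V$ such that $V$ and $V^*$ have cotype 2 and $V^*$ is an infinite dimensional Grothendieck space with the Dunford–Pettis property. Thus a nonreflexive dual Grothendieck space need not contain $\ell_\infty$ or have the Pełczyński property. The example comes from an embedding theorem valid for all Banach spaces.

We begin with the definitions. A Banach space $X$ is a *Grothendieck space* if every weak$^*$ null sequence in $X^*$ is weakly null. It has the *Pełczyński property* (V) if every operator on $X$ which is not weakly compact is an isomorphism on some copy of $c_0$. It has the *Dunford–Pettis property* if $f_n(x_n)\to0$ whenever $(x_n)\subset X$ and $(f_n)\subset X^*$ are weakly null. Following Ostrovskii [O], we write $X\in TNNS$ if $X^*$ has a total subspace which norms no infinite dimensional subspace of $X$.

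Ostrovskii characterized the separable spaces in $TNNS$. For arbitrary spaces he showed that $X\notin TNNS$ provided that

$$\text{every strictly singular operator on }X\text{ is weakly compact,}\tag{$*$}$$

and he observed that (V) implies $(*)$. For separable spaces the two conditions are equivalent (Proposition 5.1). For dual spaces there is an intermediate condition: (V) implies the Grothendieck property, which implies $(*)$ [GK, Section 3.1]. This leads to three questions.

1) Does every dual Grothendieck space have property (V)? If it is nonreflexive, must it at least contain $\ell_\infty$?

2) If a nonreflexive space has Grothendieck bidual and Grothendieck ultrapowers, must it contain the spaces $\ell_\infty^n$ uniformly?

3) Which dual spaces embed into dual Grothendieck spaces that do not contain $c_0$?

Questions of this kind go back to Diestel [D]. The versions for arbitrary spaces appear as Problems 3 and 4 in [GK]; see also [Pa]. Haydon [Ha] and, under the continuum hypothesis, Talagrand [T] found nonreflexive Grothendieck spaces without $\ell_\infty$. These are $C(K)$-spaces, so they have (V), and they are not duals. Property (V) also holds for $H^\infty$ [B], for von Neumann algebras [Pf], and for $\ell_\infty(E)$ with $E$ superreflexive [LLWZ].

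Duality is a serious restriction here. The predual of a nonreflexive Grothendieck space is weakly sequentially complete and therefore contains $\ell_1$. Hence the space itself contains $L_1$ [Pe2], [Hg], and has neither the Schur nor the Radon–Nikodým property. Also, every infinite dimensional dual $\mathcal L_\infty$-space contains $\ell_\infty$. So spaces like those of [BP] cannot give a counterexample.

Our main result (Theorem 2.1) embeds any Banach space $Y$ into a space $X$ such that $X/Y$ and $X^*$ have cotype 2, while the bidual and the ultrapowers of $X$ are Grothendieck spaces with the Dunford–Pettis property. If $Y$ has cotype 2, so has $X$. Questions 1 and 2 therefore have negative answers, with the best possible cotype. The answer to question 3 is: all dual spaces that do not contain $c_0$ (Corollary 2.7).

The scheme of the construction is due to Pisier [P3], who iterated a push-out of Kisliakov [K] while controlling the cotype. The new ingredient is a family of finite dimensional pairs, defined by adapted processes, which fits this scheme and forces the Grothendieck property. Section 3 shows that these pairs fit the scheme. Section 4 constructs an auxiliary norm, a tree version of the type 2 spaces of Pisier and Xu [PX], for which we claim no novelty. Our use of the branches of the tree is modelled on the James tree space [J], [LS]. Section 5 returns to total subspaces.

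Scalars are real, $B(X)$ is the unit ball of $X$, and $C$ denotes absolute constants. Finite sets carry the uniform probability. The variable $\varepsilon=(\varepsilon_i)$ ranges over $\Delta_n=\{-1,1\}^n$. A space has *cotype $q$ with constant $c$* if $(\sum\|x_i\|^q)^{1/q}\le c\,\mathbb E\|\sum\varepsilon_ix_i\|$ for all finite families $(x_i)$. For a vector-valued function $\Phi$ on $\Delta_n$ put $\operatorname{Rad}\Phi=\sum_i\varepsilon_i\,\mathbb E(\varepsilon_i\Phi)$. We use the Khintchine and Kahane inequalities, and the fact that if $E$ has type 2, then $\operatorname{Rad}$ is bounded on $L_2(\Delta_n;E)$ uniformly in $n$ [P2].

## 2. Main result

**2.1. Theorem.** *Every infinite dimensional Banach space $Y$ is isometric to a subspace of a Banach space $X$ of the same density character with the following properties.*

(a) *The spaces $X/Y$ and $X^*$ have cotype 2. If $Y$ has cotype $q$, $2\le q<\infty$, then $X$ has cotype $q$.*

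(b) *The spaces $X^{**},X^{(4)},\dots$, and all ultrapowers of $X$ with respect to countably incomplete ultrafilters, are Grothendieck spaces with the Dunford–Pettis property.*

We first describe the finite dimensional spaces from which $X$ is built.

Make $\mathbb N=\{1,2,\dots\}$ into a dyadic tree, the successors of $j$ being $2j$ and $2j+1$. A *branch* is a sequence $\beta=(\beta_0,\beta_1,\dots)$ with $\beta_0=1$ in which each further term is a successor of the preceding one. A *segment* is a finite or infinite set of consecutive terms of a branch. For $w\in c_{00}$ put $w(I)=\sum_{j\in I}w_j$ and $\pi_jw=(w_1,\dots,w_j,0,\dots)$.

**2.2. Lemma.** *There is a norm $N$ on $c_{00}$ such that*

(a) *$N(\pi_jw)\le N(w)\le\|w\|_1$;*

(b) *$\sum_{i=1}^M|w(I_i)|\le CM^{3/4}N(w)$ for any pairwise disjoint segments $I_1,\dots,I_M$;*

(c) *$(c_{00},N)$ has type 2.*

The proof is given in Section 4.

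Put $\delta_j=5^{-j}$, so that $\sum\delta_j=1/4$. Let $P_1,\dots,P_k$ be nonempty finite sets and $\Omega=P_1\times\dots\times P_k$. Write $\mathbb E_j$ for the average over the coordinate $\omega_j$ alone.

Let $\mathcal A$ be the space of *adapted* sequences $\psi=(\psi_1,\dots,\psi_k)$, that is, of sequences in which $\psi_j$ is a real function of $\omega_1,\dots,\omega_j$. For $\omega\in\Omega$ put

$$N_\omega(\psi)=N(\psi_1(\omega),\dots,\psi_k(\omega),0,\dots),\qquad H_\omega(\psi)=\Big(\sum_j\delta_j^{-2}(\mathbb E_j\psi_j^2)(\omega)\Big)^{1/2},$$

$$|\psi|_\omega=N_\omega(\psi)+H_\omega(\psi),\qquad \|\psi\|=\max_\omega|\psi|_\omega .$$

Let $\mathcal B$ be the space of sequences $\xi=(\xi_1,\dots,\xi_k)$, where $\xi_j:P_j\to\mathbb R$, with the norm

$$\|\xi\|=\max\Big\{\max_{j,p}|\xi_j(p)|,\ \Big(\sum_j\delta_j^{-2}\,\mathbb E\xi_j^2\Big)^{1/2}\Big\}.$$

Define $R:\mathcal A\to\mathcal B$ by $(R\psi)_j=\mathbb E(\psi_j\mid\omega_j)$.

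A pair $S\subset D$ of finite dimensional spaces is called *$\lambda$-admissible* if $D$ has cotype 2 with constant $\lambda$, and for all $d_1,\dots,d_n\in D$ there are $s_1,\dots,s_n\in S$ with

$$\mathbb E\Big\|\sum\varepsilon_i(d_i-s_i)\Big\|\le\lambda\,\mathbb E\operatorname{dist}\Big(\sum\varepsilon_id_i,S\Big).\tag{1}$$

**2.3. Theorem.** *There is an absolute constant $\lambda\ge1$ such that, for all $k$ and all $P_1,\dots,P_k$:*

(a) *every $\xi\in\mathcal B$ equals $R\psi$ for some $\psi$ with $\|\psi\|\le6\|\xi\|$;*

(b) *the pair $R^*(\mathcal B^*)\subset\mathcal A^*$ is $\lambda$-admissible;*

(c) *the pair $\operatorname{lin}\{\varepsilon_1,\dots,\varepsilon_k\}\subset L_1(\Delta_k)$ is $\lambda$-admissible.*

Section 3 contains the proof. Fix this $\lambda$ and put $\eta=1/(2\lambda+2)$. The next lemma is essentially from [P3].

**2.4. Lemma.** *Let $S\subset D$ be $\lambda$-admissible, let $E$ be a Banach space, and let $u:S\to E$ satisfy $\|u\|\le\eta$. Put*

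$$E_1=(E\oplus_1D)/\{(-us,s):s\in S\}.$$

*Then $E_1$ contains $E$ isometrically, and $u$ extends to an operator $D\to E_1$ of norm at most 1. If $E$ has cotype $q$ with constant $c\ge2\lambda^2$, then so has $E_1$.*

Proof. The embedding $x\mapsto[(x,0)]$ is isometric because $\|x-us\|+\|s\|\ge\|x\|$. The extension is $d\mapsto[(0,d)]$.

Let $z_i=[(x_i,d_i)]$, and write $x=\sum\varepsilon_ix_i$ and $d=\sum\varepsilon_id_i$. By (1) we can choose the representatives so that $\mathbb E\|d\|\le\lambda\,\mathbb E\operatorname{dist}(d,S)$. For each $\varepsilon$ take $s=s(\varepsilon)\in S$ with

$$\Big\|\sum\varepsilon_iz_i\Big\|=\|x-us\|+\|d+s\|.$$

Put $a=\mathbb E\|x-us\|$ and $b=\mathbb E\|d+s\|$. Then $\mathbb E\|d\|\le\lambda b$. Hence $\mathbb E\|s\|\le(\lambda+1)b$ and $\mathbb E\|x\|\le a+b/2$. Therefore

$$\Big(\sum\|z_i\|^q\Big)^{1/q}\le c\,\mathbb E\|x\|+\lambda\,\mathbb E\|d\|\le c(a+b/2)+\lambda^2b\le c(a+b).\qquad\square$$

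*Construction of $X$ and proof of Theorem 2.1(a).* Up to isometry, Theorem 2.3 lists countably many pairs. Put $X_0=Y$. Given $X_m$, choose for each pair a dense set of operators in the ball of radius $\eta$ of $L(S,X_m)$, of cardinality at most the density of $Y$. Well-order all these operators and apply Lemma 2.4 to them in turn, taking the completion of the union at limit stages. Call the result $X_{m+1}$. Let $X$ be the completion of $\bigcup X_m$. It has the same density as $Y$.

Every $u:S\to X$ with $\|u\|\le\eta$ lies within $\eta/2$ of the restriction of an operator $D\to X$ of norm at most 1. Apply this repeatedly to the remainders and sum the resulting series. For each of our pairs we obtain:

$$\text{every }u:S\to X\text{ has an extension }\tilde u:D\to X\text{ with }\|\tilde u\|\le2\eta^{-1}\|u\|.\tag{2}$$

By Lemma 2.4, $X$ has cotype $q$ if $Y$ has. If $Y\subset E$, then $E_1/Y$ is obtained from $E/Y$ by the same construction, with $u$ followed by the quotient map. Starting from the zero space, we see that $X/Y$ has cotype 2.

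Let $f_1,\dots,f_k\in X^*$ and $x_1,\dots,x_k\in X$ with $\sum\|x_i\|^2\le1$. The operator $\varepsilon_i\mapsto x_i$ on $\operatorname{lin}\{\varepsilon_i\}\subset L_1(\Delta_k)$ has norm at most $C$. By (2) there is $\Phi:\Delta_k\to X$, bounded by $C$, with $\mathbb E(\varepsilon_i\Phi)=x_i$. Hence

$$\sum f_i(x_i)=\mathbb E\Big\langle\sum\varepsilon_if_i,\Phi\Big\rangle\le C\,\mathbb E\Big\|\sum\varepsilon_if_i\Big\|.$$

Taking the supremum over $(x_i)$ shows that $X^*$ has cotype 2. $\square$

Now let $Z=X_{\mathcal U}$, where $\mathcal U$ is countably incomplete. Both properties in Theorem 2.1(b) will follow from one statement.

**2.5. Proposition.** *Let $P_1,P_2,\dots$ be nonempty finite sets. Suppose that $z_j:P_j\to B(Z)$ and $g_j:P_j\to B(Z^*)$ satisfy*

$$\mathbb E\,f(z_j)^2\le2^{-j}\delta_j^2\qquad(f\in B(Z^*),\ j\in\mathbb N),\tag{3}$$

$$\lim_j\max_{p\in P_j}|\langle g_j(p),z\rangle|=0\qquad(z\in Z).\tag{4}$$

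*Then $\inf_j\mathbb E\langle g_j,z_j\rangle\le0$.*

Proof. We replace $(z_j)$ by an adapted process which can be summed along every branch, and then use dominated convergence.

*The process.* Let $\mathcal A_k,\mathcal B_k$ be the spaces associated with $P_1,\dots,P_k$. Let $T_k:\mathcal B_k^*\to Z$ send the functional $\xi\mapsto\xi_j(p)$ to $z_j(p)$. By (3), $\|T_k\|\le1$.

Choose representatives $z_j(p)=(z_j^\iota(p))_\iota$. They define operators $T_k^\iota:\mathcal B_k^*\to X$, and $\lim_{\mathcal U}\|T_k^\iota\|\le1$ because $\mathcal B_k$ is finite dimensional. Take sets $U_1\supset U_2\supset\cdots$ in $\mathcal U$ with empty intersection such that $\|T_k^\iota\|\le2$ for $\iota\in U_k$. Let $k(\iota)$ be the largest $k$ with $\iota\in U_k$, and let $k(\iota)=0$ off $U_1$. Then $\lim_{\mathcal U}k(\iota)=\infty$.

For $k=k(\iota)\ge1$, Theorem 2.3(a) shows that $R^*b\mapsto T_k^\iota b$ is a well-defined operator on $R^*(\mathcal B_k^*)$ of norm at most 12. Extend it to $\mathcal A_k^*$ by (2). Let $d_j^\iota(\omega)\in X$ be the image of the functional $\psi\mapsto\psi_j(\omega)$. Then $d^\iota$ is adapted, $\mathbb E(d_j^\iota\mid\omega_j)=z_j^\iota$ for $j\le k$, and

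$$\|f(d^\iota)\|_{\mathcal A_k}\le C\|f\|\qquad(f\in X^*).\tag{5}$$

Put $d_j^\iota=0$ for $j>k(\iota)$. For $\omega\in\prod_{j\ge1}P_j$ and any finite or infinite segment $I$, define elements of $Z$ by

$$d_j(\omega)=(d_j^\iota(\omega))_\iota,\qquad d_I(\omega)=\Big(\sum_{j\in I}d_j^\iota(\omega)\Big)_\iota .$$

The vector $d_j$ depends only on $\omega_1,\dots,\omega_j$. The term $H_\omega$ in (5) gives the second of the relations

$$\mathbb E(d_j\mid\omega_j)=z_j(\omega_j),\qquad\|\mathbb E_jd_j\|\le C\delta_j.\tag{6}$$

The term $N_\omega$ and Lemma 2.2(b) give $\|\sum_{i\le M}\pm d_{I_i}(\omega)\|\le CM^{3/4}$ for pairwise disjoint segments and all signs. Hence

$$\sum_{i=1}^M|\langle g,d_{I_i}(\omega)\rangle|\le CM^{3/4}\qquad(g\in B(Z^*)).\tag{7}$$

*Sums along branches.* Let $g\in B(Z^*)$. By (7), the series

$$G(\omega,\beta;g)=\sum_{j\in\beta}\langle g,d_j(\omega)\rangle$$

has partial sums bounded by $C$. It converges, since otherwise there would be infinitely many disjoint segments with sums bounded away from zero, contrary to (7).

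Fix $\omega$ and $g$, and put $e(\beta)=\langle g,d_\beta(\omega)\rangle-G(\omega,\beta;g)$. This is the limit of $\langle g,d_I(\omega)\rangle$ as $I$ runs through the tails of $\beta$. Any $M$ distinct branches have pairwise disjoint tails, so by (7) the sum of $|e(\beta)|$ over these branches is at most $CM^{3/4}$. Consequently $e(\beta)=0$ for all but countably many $\beta$.

Now let $\omega$ have the product distribution, and let $\beta$ be chosen independently by fair coin tossing. Define

$$F_m(\omega,\beta)=G\big(\omega,\beta;g_{\beta_m}(\omega_{\beta_m})\big).$$

These are uniformly bounded Borel functions. There are only countably many functionals $g_j(p)$. Hence for each $\omega$, and all $\beta$ outside a countable set,

$$F_m(\omega,\beta)=\langle g_{\beta_m}(\omega_{\beta_m}),d_\beta(\omega)\rangle\qquad\text{for all }m.$$

The right side tends to zero by (4). Fubini's theorem and dominated convergence yield $\mathbb EF_m\to0$.

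*The expectation.* Fix $\beta$ and put $j=\beta_m$. Since the partial sums are bounded,

$$\mathbb E_\omega F_m=\sum_{l\in\beta}\mathbb E\langle g_j(\omega_j),d_l(\omega)\rangle .$$

By (6), the term $l=j$ equals $\mathbb E\langle g_j,z_j\rangle$. For $l>j$, averaging first over $\omega_l$ bounds the term by $C\delta_l$. For $l<j$, the vector $d_l$ is independent of $\omega_j$. Thus

$$|\mathbb E_\omega F_m-\mathbb E\langle g_j,z_j\rangle|\le\sum_{l<j}\max_p|\langle g_j(p),\mathbb Ed_l\rangle|+C\sum_{l>j}\delta_l .$$

Since $\|\mathbb Ed_l\|\le C\delta_l$, condition (4) shows that the right side tends to zero as $j\to\infty$. As $\beta_m\ge2^m$, we conclude that $\inf_j\mathbb E\langle g_j,z_j\rangle\le\lim_m\mathbb EF_m=0$. $\square$

*Proof of Theorem 2.1(b).* Suppose that $(f_n)\subset Z^*$ is weak$^*$ null but not weakly null. Passing to a subsequence and multiplying by bounded scalars, we may assume that $z^{**}(f_n)=1$ for some $z^{**}\in Z^{**}$. Put $a=\|z^{**}\|+1$ and $b=\sup\|f_n\|$. Using Helly's lemma and weak$^*$ nullity alternately, choose a further subsequence and vectors $y_n\in aB(Z)$ with

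$$f_m(y_n)=1\quad(m\le n),\qquad|f_m(y_n)|\le1/2\quad(m>n).$$

For each $j$ take an integer $K\ge2^j\delta_j^{-2}$. Put $J=\{j+1,\dots,j+2^K\}$ and $P_j=\{1,\dots,K\}\times J$. For $p=(l,n)$ let $I$ be the dyadic subinterval of $J$ of length $2^l$ that contains $n$. Let $I^-$ and $I^+$ be its left and right halves. Define

$$z_j(p)=\frac1{2a}\Big(\frac1{|I^+|}\sum_{i\in I^+}y_i-\frac1{|I^-|}\sum_{i\in I^-}y_i\Big),\qquad g_j(p)=\frac1b\,f_{\min I^+}.$$

Then (4) holds and $\langle g_j(p),z_j(p)\rangle\ge1/(4ab)$.

For $f\in B(Z^*)$ let $h_l(n)$ be the average of $f(y_i)/a$ over the dyadic interval of length $2^l$ containing $n$. Then $|f(z_j(l,n))|=|h_{l-1}(n)-h_l(n)|$. These martingale differences are orthogonal on $J$ and $|h_0|\le1$, so $\mathbb Ef(z_j)^2\le1/K$. Hence (3) holds, and Proposition 2.5 is contradicted. Thus $Z$ is a Grothendieck space.

Suppose next that $(y_n)\subset B(Z)$ and $(f_n)\subset B(Z^*)$ are weakly null and $f_n(y_n)\ge c>0$. The functions $f\mapsto f(y_n)^2$ are weak$^*$ continuous on $B(Z^*)$, uniformly bounded, and pointwise null. So they form a weakly null sequence in $C(B(Z^*))$. By Mazur's theorem, some convex combination of those with $n\ge j$, with rational coefficients, has norm at most $2^{-j}\delta_j^2$. Write this combination as the average over a finite family of indices $(n(p))_{p\in P_j}$, with repetitions allowed. Then $z_j(p)=y_{n(p)}$ and $g_j(p)=f_{n(p)}$ contradict Proposition 2.5. Thus $Z$ has the Dunford–Pettis property.

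Finally, the bidual of any Banach space is isometric to a complemented subspace of one of its ultrapowers [He], and an iterated ultrapower is an ultrapower. Hence each $X^{(2n)}$, $n\ge1$, is complemented in an ultrapower of $X$. Being a dual space, $X^{(2n)}$ is also complemented, by weak$^*$ limits, in its own ultrapower along a free ultrafilter on $\mathbb N$. So the ultrafilter may be taken countably incomplete. Both properties pass to complemented subspaces, which finishes the proof. $\square$

**2.6. Corollary.** *Let $Y$ be a separable infinite dimensional space of cotype $q<\infty$. There is a separable space $V$ of cotype 2 such that $V^*$ contains $Y$ isometrically and is a Grothendieck space of cotype $q$ with the Dunford–Pettis property. The space $V^*$ is nonreflexive, contains no copy of $c_0$, and fails* (V).

Proof. Take $X$ from Theorem 2.1. Every separable subspace of $X^*$ lies in a separable subspace $V$ which admits a norm-one linear extension operator $V^*\to X^{**}$ [HM]. Choose such a $V$ that norms $Y$ with constant 1. Then $Y$ embeds isometrically into $V^*$, and $V^*$ is isometric to a complemented subspace of $X^{**}$. The space $X^{**}$ has cotype $q$ by local reflexivity, so $V^*$ has all the properties listed in the second sentence.

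A reflexive space with the Dunford–Pettis property is finite dimensional, and finite cotype excludes $c_0$. The identity of $V^*$ therefore shows that (V) fails. $\square$

**2.7. Corollary.** *Every dual space $W^*$ not containing $c_0$ is isometric to a weak$^*$ closed subspace of a dual Grothendieck space not containing $c_0$.*

Proof. We may assume that $W$ is infinite dimensional. Apply Theorem 2.1 to $Y=W^*$, and put $V=\{f\in X^*:f|_Y\in W\}$. Restriction to $Y$ is a metric surjection $V\to W$ with kernel $(X/Y)^*$. Thus $W^*$ is a weak$^*$ closed subspace of $V^*$, and $V^*/W^*=(X/Y)^{**}$ has cotype 2. Not containing $c_0$ is a three-space property [CG]. The space $V^*$ is Grothendieck because it is a quotient of $X^{**}$. $\square$

**2.8. Remark.** If $Y$ has cotype 2, then $X$ and all its successive duals have cotype 2 and the Dunford–Pettis property. The first assertion follows from local reflexivity. The second holds because the Dunford–Pettis property passes from $E^*$ to $E$.

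## 3. Admissible pairs

Here we prove Theorem 2.3. For $\Phi:\Delta_n\to\mathcal A$ put

$$\|\Phi\|_\infty=\max_\varepsilon\|\Phi(\varepsilon)\|,\qquad[\Phi]=\max_\omega\big(\mathbb E_\varepsilon|\Phi(\varepsilon)|_\omega^2\big)^{1/2}.$$

Each seminorm $|\cdot|_\omega$ is induced by a linear map into the fixed space $(c_{00},N)\oplus_1\ell_2$, which has type 2. Therefore

$$[\operatorname{Rad}\Phi]\le C[\Phi]\le C\|\Phi\|_\infty,\qquad\Big[\sum\varepsilon_i\psi^i\Big]\le C\Big(\sum\|\psi^i\|^2\Big)^{1/2}.\tag{8}$$

For $\xi:\Delta_n\to\mathcal B$ define $\xi^\sharp\in\mathcal B$ by $\xi^\sharp_j(p)=(\mathbb E_\varepsilon\,\xi_j(\varepsilon,p)^2)^{1/2}$. Lemma 2.2(b) gives $|\psi_j(\omega)|\le C|\psi|_\omega$. Also $\sum_j\delta_j^{-2}\mathbb E\psi_j^2=\mathbb E_\omega H_\omega(\psi)^2$. Together with Jensen's inequality, these give

$$\|R\psi\|\le C\|\psi\|,\qquad\|(R\Phi)^\sharp\|\le C[\Phi].\tag{9}$$

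We need three lemmas. The first lifts through $R$ with two estimates at once.

**3.1. Lemma.** *Let $a,b>0$, and let $\xi:\Delta_n\to\mathcal B$ satisfy $\|\xi(\varepsilon)\|\le a$ for all $\varepsilon$ and $\|\xi^\sharp\|\le b$. Then there is $\Lambda:\Delta_n\to\mathcal A$ with $R\Lambda=\xi$, $\|\Lambda\|_\infty\le6a$ and $[\Lambda]\le6b$.*

Proof. Let $\chi_j(\varepsilon,\omega)$ be the indicator of the event

$$\sum_{l<j}|\xi_l(\varepsilon,\omega_l)|\le a\quad\text{and}\quad\sum_{l<j}\xi_l^\sharp(\omega_l)\le b.$$

We have $\mathbb E_\omega|\xi_l|\le\delta_la$ and $\mathbb E_\omega\xi_l^\sharp\le\delta_lb$. By Markov's inequality, $m_j(\varepsilon)=\mathbb E_\omega\chi_j\ge1/2$. Put

$$\Lambda_j(\varepsilon,\omega)=\xi_j(\varepsilon,\omega_j)\,\chi_j(\varepsilon,\omega)/m_j(\varepsilon).$$

Since $\chi_j$ depends only on $\varepsilon,\omega_1,\dots,\omega_{j-1}$, this sequence is adapted and $R\Lambda=\xi$.

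The first stopping condition and the bound $|\xi_j|\le a$ give $\sum_j|\Lambda_j(\varepsilon,\omega)|\le4a$. Also $H_\omega(\Lambda)\le2a$. By Lemma 2.2(a), $\|\Lambda\|_\infty\le6a$.

Fix $\omega$, and let $J$ be the set of $j$ which satisfy the second stopping condition. By Minkowski's inequality,

$$\Big(\mathbb E_\varepsilon\Big(\sum_j|\Lambda_j|\Big)^2\Big)^{1/2}\le2\sum_{j\in J}\xi_j^\sharp(\omega_j)\le4b.$$

Moreover $\mathbb E_\varepsilon H_\omega(\Lambda)^2\le4\sum_j\delta_j^{-2}\mathbb E(\xi_j^\sharp)^2\le4b^2$. Hence $[\Lambda]\le6b$. $\square$

**3.2. Lemma.** *Let $\Psi=\sum\varepsilon_i\psi^i$ with $\psi^i\in\mathcal A$ and $[\Psi]\le1$, and let $A\ge1$. There is $\Phi:\Delta_n\to\mathcal A$ with $\|\Phi\|_\infty\le2A$ and $[\Psi-\Phi]\le C/A$.*

Proof. Let $\chi_j(\varepsilon,\omega)$ be the indicator of the event

$$N_\omega(\pi_j\Psi(\varepsilon))\le A\quad\text{and}\quad H_\omega(\pi_j\Psi(\varepsilon))\le A.$$

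Both quantities are nondecreasing in $j$. As functions of $\omega$, the first depends only on $\omega_1,\dots,\omega_j$, and the second only on $\omega_1,\dots,\omega_{j-1}$. So $\Phi_j=\chi_j\Psi_j$ defines an adapted sequence.

At each $\omega$ the sequence $\Phi$ is an initial part of $\Psi$, and $N_\omega(\Phi)\le A$. If $H_\omega(\pi_j\Psi)>A$, then $\chi_j$ vanishes for every value of $\omega_j$, and so $\mathbb E_j\Phi_j^2=0$. The remaining indices contribute at most $A^2$ to $H_\omega(\Phi)^2$. Thus $\|\Phi\|_\infty\le2A$.

Put $\Theta=\Psi-\Phi$ and $Q_\omega=\{\varepsilon:|\Psi(\varepsilon)|_\omega>A\}$. Kahane's inequality gives $\mathbb E_\varepsilon|\Psi|_\omega^4\le C$, so $\mathbb P(Q_\omega)\le CA^{-4}$. Off $Q_\omega$, all the $\chi_j(\varepsilon,\omega)$ equal 1. Hence $N_\omega(\Theta)\le2|\Psi|_\omega1_{Q_\omega}$, and the Cauchy–Schwarz inequality gives $\mathbb E_\varepsilon N_\omega(\Theta)^2\le CA^{-2}$.

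Similarly, by Khintchine's inequality, for every $j$ and every $\omega'\in\Omega$,

$$\mathbb E_\varepsilon\Theta_j(\omega')^2\le\big(\mathbb E_\varepsilon\Psi_j(\omega')^4\big)^{1/2}\,\mathbb P(Q_{\omega'})^{1/2}\le CA^{-2}\,\mathbb E_\varepsilon\Psi_j(\omega')^2 .$$

Apply $\delta_j^{-2}\mathbb E_j$ and sum over $j$. This gives $\mathbb E_\varepsilon H_\omega(\Theta)^2\le CA^{-2}\mathbb E_\varepsilon H_\omega(\Psi)^2\le CA^{-2}$. $\square$

**3.3. Lemma.** *Let $\mathcal C$ be either $\mathcal A$ or $\ker R$, and let $\Psi=\sum\varepsilon_i\psi^i$ with $\psi^i\in\mathcal C$. There is $\Phi:\Delta_n\to\mathcal C$ with $\operatorname{Rad}\Phi=\Psi$ and $\|\Phi\|_\infty\le C[\Psi]$.*

Proof. Assume $[\Psi]\le1$, and take $\Phi^0$ from Lemma 3.2. If $\mathcal C=\mathcal A$, put $\Phi^1=\Phi^0$.

If $\mathcal C=\ker R$, put $\xi=R\Phi^0=R(\Phi^0-\Psi)$. By (9), the first expression gives $\|\xi(\varepsilon)\|\le CA$, and the second gives $\|\xi^\sharp\|\le C/A$. Take $\Lambda$ from Lemma 3.1 and put $\Phi^1=\Phi^0-\Lambda$.

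In both cases $\Phi^1$ takes values in $\mathcal C$, $\|\Phi^1\|_\infty\le CA$ and $[\Psi-\Phi^1]\le C/A$. The remainder

$$\Psi-\operatorname{Rad}\Phi^1=\operatorname{Rad}(\Psi-\Phi^1)$$

is again a Rademacher sum with coefficients in $\mathcal C$. By (8) it satisfies $[\Psi-\operatorname{Rad}\Phi^1]\le1/2$ when $A$ is a sufficiently large absolute constant. Repeat the argument with the remainders and sum the geometric series. $\square$

*Proof of Theorem 2.3.* Part (a) is Lemma 3.1 for a constant function $\xi$.

(b) Put $D=\mathcal A^*$ and $S=R^*(\mathcal B^*)$, so that $S^\perp=\ker R$. Let $d=\sum\varepsilon_id_i$ with $d_i\in D$.

If $\sum\|\psi^i\|^2\le1$, then (8) and Lemma 3.3 provide $\Phi$ with $\operatorname{Rad}\Phi=\sum\varepsilon_i\psi^i$ and $\|\Phi\|_\infty\le C$. Thus

$$\sum\langle d_i,\psi^i\rangle=\mathbb E\langle d,\Phi\rangle\le C\,\mathbb E\|d\|.$$

So $D$ has cotype 2 with an absolute constant.

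By the Hahn–Banach theorem, the distance in $L_1(\Delta_n;D)$ from $d$ to the subspace $\{\sum\varepsilon_is_i:s_i\in S\}$ equals $\mathbb E\langle d,\Phi^0\rangle$ for some $\Phi^0$ such that $\|\Phi^0\|_\infty\le1$ and $\operatorname{Rad}\Phi^0$ has coefficients in $\ker R$. By (8) and Lemma 3.3 there is $\Phi:\Delta_n\to\ker R$ with $\operatorname{Rad}\Phi=\operatorname{Rad}\Phi^0$ and $\|\Phi\|_\infty\le C$. Then

$$\mathbb E\langle d,\Phi^0\rangle=\mathbb E\langle d,\Phi\rangle\le C\,\mathbb E\operatorname{dist}(d,S),$$

which is (1).

(c) This part is known (see [P3]), and we recall the argument. The space $D=L_1(\Delta_k)$ has cotype 2, and $S=\operatorname{lin}\{\varepsilon_1,\dots,\varepsilon_k\}$ is $C$-isomorphic to a Hilbert space. Given a Rademacher sum $d:\Delta_n\to D$, let $s(\varepsilon)\in S$ be a point nearest to $d(\varepsilon)$. Kahane's inequality in $D/S$ gives $\|d-s\|_{L_2}\le C\,\mathbb E\operatorname{dist}(d,S)$.

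Let $T$ multiply the Walsh functions of degree $r$ by $2^{-r}$. It is convolution with a probability measure, and hence a contraction on $L_2(\Delta_n;D)$. The operator $2T-I$ annihilates the Walsh functions of degree 1, and its other multipliers have modulus at least $1/2$. Since $S$ is $C$-Hilbertian,

$$\|s-\operatorname{Rad}s\|_{L_2}\le C\|(2T-I)s\|_{L_2}=C\|(2T-I)(s-d)\|_{L_2}\le3C\|s-d\|_{L_2}.$$

So the coefficients of $\operatorname{Rad}s$ satisfy (1). $\square$

## 4. A norm of type 2 on the dyadic tree

Here we prove Lemma 2.2. For $w\in c_{00}$ let $\|w\|_*$ be the maximum of $|w(I)|$ over the segments that start at the root 1. Then $|w(I)|\le2\|w\|_*$ for every segment $I$. For $l\in\mathbb Z$ put

$$J_l(w)=\max\{8^{-l}\|w\|_1,\ 2^l\|w\|_*\},\qquad N(w)=\inf\Big(\sum_lJ_l(w_l)^2\Big)^{1/2}.$$

The infimum is taken over all finite decompositions $w=\sum_lw_l$ in $c_{00}$.

Part (a) of Lemma 2.2 holds because $J_0(w)=\|w\|_1$ and $\pi_j$ increases neither $\|\cdot\|_1$ nor $\|\cdot\|_*$. For pairwise disjoint segments,

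$$\sum_{i=1}^M|w_l(I_i)|\le\min\{8^l,\ 2M2^{-l}\}\,J_l(w_l),\qquad\sum_{l\in\mathbb Z}\min\{8^l,\ 2M2^{-l}\}\le CM^{3/4}.$$

This proves (b), and shows that the seminorm $N$ is a norm. Part (c) rests on a chaining estimate at a single scale.

**4.1. Lemma.** *Let $l\in\mathbb Z$, $w^1,\dots,w^n\in c_{00}$ and $a^2=\sum_iJ_l(w^i)^2$. Then $w=\sum\varepsilon_iw^i$ is a finite sum of functions $v_{m,r}:\Delta_n\to c_{00}$, $m,r\ge0$, such that*

$$\big(\mathbb E\,J_{l+m-2r}(v_{m,r})^2\big)^{1/2}\le C\,2^{-m-r}a.$$

Proof. Assume $a>0$. Give the node $j$ the weight $\rho_j=\sum_iJ_l(w^i)|w^i_j|$. The total weight is at most $8^la^2$. For every segment $I$,

$$\mathbb E\,w(I)^2=\sum_iw^i(I)^2\le2^{1-l}\rho(I).\tag{10}$$

For $m\ge0$ put $\tau_m=2^{-l}16^{-m}a^2$. Examine the nodes in decreasing numerical order, starting from the largest node of positive weight. Mark a node if it begins a segment of weight greater than $\tau_m$ which contains no node marked so far. The segments witnessing different marks are disjoint. Hence the set $\mathcal M_m$ of marked nodes has at most $16^{l+m}$ elements. Every segment avoiding $\mathcal M_m$ has weight at most $\tau_m$.

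Let $\sigma(j)$ be the sum of $w$ along the path from the root to $j$. Let $V_m(j)$ be the value of $\sigma$ at the last node of $\mathcal M_m$ on this path, and let $V_m(j)=0$ if there is no such node. Put $V_{-1}=0$ and $\mathcal M_{-1}=\emptyset$. By (10),

$$\|\sigma(j)-V_m(j)\|_{L_2}\le\sqrt2\,2^{-l}4^{-m}a.$$

This also holds for $m=-1$, since $\|\sigma(j)\|_{L_2}\le2^{-l}a$. Moreover $V_m=\sigma$ as soon as $\tau_m$ is smaller than every positive weight.

Thus $\sigma$ is a finite sum of the functions $U_m=V_m-V_{m-1}$, $m\ge0$. Each $U_m(j)$ is a scalar Rademacher sum of $L_2$-norm at most

$$\gamma=8\cdot2^{-l}4^{-m}a.$$

Let $\varphi_r$ be the truncation of a real number to the interval $[-2^r\gamma,2^r\gamma]$, and let $\varphi_{-1}=0$. Put $U_{m,r}=\varphi_r(U_m)-\varphi_{r-1}(U_m)$. Then $|U_{m,r}|\le2^r\gamma$. By Hoeffding's inequality,

$$\mathbb P(U_{m,r}(j)\ne0)\le p_r:=2\exp(-4^r/8).$$

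Define $v_{m,r}(j)=U_{m,r}(j)-U_{m,r}(\lfloor j/2\rfloor)$, where $U_{m,r}(0)=0$. Only finitely many of these functions are nonzero, and their sum is $w$. The vector $v_{m,r}$ is supported in $\mathcal M_m\cup\mathcal M_{m-1}$, and its sums along paths from the root are the values of $U_{m,r}$. Consequently

$$\|v_{m,r}\|_*\le2^r\gamma,\qquad\big(\mathbb E\|v_{m,r}\|_1^2\big)^{1/2}\le4\cdot16^{l+m}\,2^r\gamma\sqrt{p_r}.$$

Multiply the first bound by $2^{l+m-2r}$ and the second by $8^{-(l+m-2r)}$. The results are $8\cdot2^{-m-r}a$ and $32\cdot2^{-m}128^r\sqrt{p_r}\,a$. Both are at most $C2^{-m-r}a$. $\square$

*Proof of Lemma 2.2(c).* Let $w^i=\sum_lw^i_l$ be finite decompositions. For each $l$, Lemma 4.1 gives a decomposition $\sum_i\varepsilon_iw_l^i=\sum_{m,r}v^l_{m,r}$. For fixed $m$ and $r$, the definition of $N$ gives

$$\mathbb E\,N\Big(\sum_lv^l_{m,r}\Big)^2\le\sum_l\mathbb E\,J_{l+m-2r}(v^l_{m,r})^2\le C\,4^{-m-r}\sum_{i,l}J_l(w^i_l)^2 .$$

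Take square roots, sum over $m$ and $r$, and pass to the infimum over the decompositions. We get $(\mathbb EN(\sum\varepsilon_iw^i)^2)^{1/2}\le C(\sum N(w^i)^2)^{1/2}$. $\square$

## 5. Remarks on total subspaces and the Pełczyński property

Among separable spaces, condition $(*)$ gives nothing beyond (V).

**5.1. Proposition.** *A separable Banach space $X$ satisfies $(*)$ if and only if it has property* (V).

Proof. Property (V) clearly implies $(*)$. Conversely, let $T:X\to E$ fix no copy of $c_0$ and fail to be weakly compact. We may assume that $E$ is separable. There is a bounded sequence $(e_n^*)\subset E^*$ such that $(T^*e_n^*)$ has no weakly convergent subsequence. Passing to a subsequence and subtracting its weak$^*$ limit, we may assume that $(e_n^*)$ is weak$^*$ null.

The operator $x\mapsto(e_n^*(Tx))$ from $X$ to $c_0$ is not weakly compact and fixes no copy of $c_0$. Every infinite dimensional subspace of $c_0$ contains $c_0$, so this operator is strictly singular. Hence $(*)$ fails. $\square$

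The equivalence breaks down already for duals of separable spaces.

**5.2. Corollary.** *There is a weak$^*$ closed subspace $Z$ of $\ell_\infty$, of cotype 2 and containing $\ell_1$, which satisfies $(*)$ and fails* (V). *Every separable subspace of $Z$ containing $\ell_1$ belongs to $TNNS$, but $Z\notin TNNS$.*

Proof. Let $Z=V^*$, where $V$ is given by Corollary 2.6 for $Y=\ell_1$ and $q=2$. Since $V$ is a quotient of $\ell_1$, its dual is a weak$^*$ closed subspace of $\ell_\infty$.

An operator on a Grothendieck space which fixes no copy of $\ell_1$ is weakly compact [GK, Theorem 3.1.10]. So $Z$ satisfies $(*)$, and $Z\notin TNNS$ by [O, Proposition 4.1].

A separable space containing $\ell_1$ has $C[0,1]$, and hence $c_0$, as a quotient [Pe2]. For a subspace of $Z$, a quotient map onto $c_0$ is strictly singular, because $Z$ does not contain $c_0$. By [O, Theorem 2.1], a separable space with a strictly singular quotient map onto a nonquasireflexive space belongs to $TNNS$. $\square$

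The space $Z$ has a countable norming set of functionals. So its failure to belong to $TNNS$ is explained neither by the cardinality argument of [O, Section 4] nor by the Pełczyński property [Pe1].

Our examples of cotype 2 fail the approximation property. Indeed, a space with that property which has cotype 2 together with its dual is isomorphic to a Hilbert space [P1]. We do not know the answer to the following question.

**Problem.** Does every nonreflexive dual Grothendieck space with the approximation property contain $\ell_\infty$?
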